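# The space hierarchy of single-pass streaming CSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite Max-CSP has thresholds $\alpha_1\le\alpha_2\le\cdots$ such that, in one pass, ratios below $\alpha_t$ are achievable in $\widetilde O(n^{1-1/t})$ space and ratios above $\alpha_t$ require $\Omega(n^{1-1/(t+1)})$ space. This determines the space complexity, up to polylogarithmic factors, at every ratio in $(0,1)$ other than the thresholds and their limit. For Max-DICUT we prove $\alpha_t<1/2$ for every $t$, so approaching ratio $1/2$ requires nearly linear space. We also show that streaming beats sketching for some CSP, and that the first threshold of Max-3AND is $2/9$.

## 1. Introduction

Fix a finite family $\mathcal F$ of predicates $[q]^k\to\{0,1\}$, with $k\ge2$ and no predicate identically zero. An instance $I$ is a nonempty list of $|I|$ constraints, each applying a predicate to $k$ distinct variables. Its value $\mathrm{val}(I)$ is the largest fraction of constraints satisfied by an assignment.

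A streaming algorithm reads $\mathrm{poly}(n)$ constraints on $n$ variables once, in adversarial order. It is an *$\alpha$-approximation* if its output lies in $[\alpha\,\mathrm{val}(I),\mathrm{val}(I)]$ with probability at least $2/3$. The *$(\gamma,\beta)$-gap problem* is to distinguish value at least $\gamma$ from value at most $\beta$.

### Previous results

**Small space.** For Max-DICUT, Chou, Golovnev and Velusamy [CGV20] showed that ratios below $4/9$ need only logarithmic space, while larger ratios need $\Omega(\sqrt n)$. Chou, Golovnev, Sudan and Velusamy [CGSV24] proved such a dichotomy for every CSP, but only for sketching algorithms.

**Intermediate space.** Saxena, Singer, Sudan and Velusamy [SSSV23] achieved ratio $0.483$ for Max-DICUT in $\widetilde O(\sqrt n)$ space by estimating a "snapshot" of the graph. The ratio was improved to $0.485$ in [HSV24]. Ratio $1/2-\varepsilon$ is achievable in space $n^{1-\Omega_\varepsilon(1)}$ [SSSV25, ABFS26].

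**Linear space.** Let $\alpha_{\rm LP}$ be the integrality ratio of the basic LP, which is $1/2$ for Max-DICUT. Every smaller ratio is achievable in space $n^{1-\Omega(1)}$ [ABF26]. Every larger ratio needs $\Omega(n)$ space [FMW26, STV26], extending the Max-Cut bound of Kapralov and Krachun [KK19].

The complexity below $\alpha_{\rm LP}$ remained open. The authors of [SSSV23] asked whether Max-DICUT has an approximation–space tradeoff, whether higher-order snapshots come with matching lower bounds, and whether snapshots extend to all CSPs. No Max-DICUT lower bound beyond $\Omega(\sqrt n)$ was known at any ratio below $1/2$, even for sketching [Sin25, Conjecture 9]. It was also open whether every CSP has a ratio at which space jumps from polylogarithmic to polynomial [FMW26], and whether streaming can beat sketching [CGSV24, STV26].

### New results

An *ordered instance* specifies, at each variable, a linear order of the constraints containing it. Every stream is an ordered instance. We use three notions.

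- A *source* is a constraint that comes first at each of its variables.
- A *tree* is an ordered instance whose variable–constraint incidence graph is a tree.
- A *homomorphism* maps variables to variables and constraints to constraints, preserving predicates and argument positions.

A *copy* of a tree $T$ in $I$ is a homomorphism that strictly preserves the order at each variable. Let $N(T,I)$ be the number of copies.

**Definition.** The *$t$-snapshot* of $I$ is the list of numbers $N(T,I)$ over all trees $T$ with at most $t$ sources. Write $I\equiv_tJ$ if $I$ and $J$ have the same $t$-snapshot, and put
$$\alpha_t=\inf\{\mathrm{val}(J)/\mathrm{val}(I):I\equiv_tJ\}.$$

**Theorem 1 (hierarchy).** Fix $\mathcal F$, $t\ge1$ and $\beta<\gamma$.

1. If some pair $I\equiv_tJ$ has $\mathrm{val}(I)>\gamma$ and $\mathrm{val}(J)<\beta$, then the $(\gamma,\beta)$-gap problem needs $\Omega(n^{1-1/(t+1)})$ space, even on bounded-degree instances. If the pair is equivalent for every $t$, it needs $\Omega(n)$.
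2. If, for some $\varepsilon>0$, no pair $I\equiv_tJ$ has $\mathrm{val}(I)\ge\gamma-\varepsilon$ and $\mathrm{val}(J)\le\beta+\varepsilon$, then $\widetilde O(n^{1-1/t})$ space suffices.
3. Every ratio below $\alpha_t$ is achievable in $\widetilde O(n^{1-1/t})$ space. Every ratio above $\alpha_t$ needs $\Omega(n^{1-1/(t+1)})$.

Constants and powers of $\log n$ may depend on all fixed parameters. Part 3 and the cited results imply $\alpha_t\to\alpha_{\rm LP}$. Hence:

| Ratio $\alpha$ | Single-pass space |
|---|---|
| $\alpha<\alpha_1$ | $\mathrm{polylog}\,n$ |
| $\alpha_{t-1}<\alpha<\alpha_t$ | $\widetilde\Theta(n^{1-1/t})$ |
| $\alpha_{\rm LP}<\alpha<1$ | $\widetilde\Theta(n)$ |

We make no claim at the thresholds themselves.

**Theorem 2.** For Max-DICUT, $\alpha_t\le\frac12-2^{-O(t^2\log(t+1))}$. Thus for every $\delta>0$ there is $\varepsilon>0$ such that $(\frac12-\varepsilon)$-approximation needs $\Omega(n^{1-\delta})$ space.

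This establishes the tradeoff called Scenario 3 in [SSSV23] and proves a strong form of [Sin25, Conjecture 9]. Since $\alpha_t\to1/2$, infinitely many exponents in the table occur for Max-DICUT.

**Theorem 3.**

1. There is a binary CSP and a ratio that is achievable by a polylogarithmic-space streaming algorithm, but for which sketching needs $\Omega(\sqrt n)$ space.
2. For Max-3AND, $\alpha_1=2/9$. This proves [Sin25, Conjecture 6].

### Methods

The algorithm samples sources and follows them forward in time. The lower bound interpolates between two random lifts and expands the derivative of the acceptance probability over connected subgraphs. Trees with at most $t$ sources cancel. For an $s$-bit algorithm, each source of a remaining subgraph costs a factor $s/n$. Large subgraphs are controlled by analytic continuation in a noise parameter.

The proof of Theorem 1 uses no earlier streaming lower bound. For example, applying part 1 to the bipartite double cover of a clique and to two disjoint cliques recovers [KK19].

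Several ingredients have precedents. Random matchings and hypercontractivity are used as in [GKKRW07, VY11, KK19], and the exponents $1-1/t$ appear in [VY11]. Our degree reduction adapts Trevisan's [Tre01], which is also used in [ABF26]. Estimating local statistics by sampling follows [SSSV25]. Lemma 3 uses a multiscale averaging idea related to [GMR08]. Triangularity of homomorphism counts goes back to Lovász, and analyticity of noise semigroups to Stein.

## 2. Properties of snapshots

An *occurrence* is a pair $(e,v)$ with $v$ a variable of the constraint $e$. A *forward step* goes from a constraint to a later one at a shared variable.

**Lemma 1.** In a tree, every constraint is reachable from a source by forward steps. A connected subinstance of a tree has no more sources than the tree.

*Proof.* Call a constraint $e$ a leaf if it meets the other constraints in only one variable $v$. By induction on leaves, the local orders extend to one linear order. This gives the first claim.

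Removing a leaf $e$ creates at most one source, namely the next constraint at $v$. It does so only if $e$ was itself a source. Every connected subinstance is obtained by such removals. ∎

In an instance of degree at most $D$, define the *rank* of $(e,v)$ as $D$ minus the number of later constraints at $v$. Call a function on these instances *$t$-linear* if it is a fixed finite linear combination of counts $N(T,\cdot)$ in which each $T$ has at most $t$ sources.

**Lemma 2.** Let $T$ be a tree with at most $t$ sources. Prescribe a rank for each occurrence, weakly increasing at each variable. The number of homomorphisms $T\to I$ whose images have these ranks is $t$-linear.

*Proof.* Suppose $e$ and $e'$ have the same prescribed rank at a shared variable. Every counted homomorphism identifies them. So either the count is zero, or we can merge them and their corresponding variables to get a smaller tree with the same count.

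Merging preserves the property that some set of at most $t$ constraints reaches all others by steps of nondecreasing rank. When no merge remains, the ranks order each variable strictly. The resulting tree has at most $t$ sources, and we are counting copies of it.

For a copy and an occurrence $(e,v)$, count the constraints at the image of $v$ that lie after the image of $e$ and before the image of the next constraint at $v$, if there is one. Call this number $g(e,v)$. Prescribing the ranks is equivalent to prescribing these gaps. For $0\le g\le D$,
$$\mathbf 1[g=g_0]=\sum_{h=g_0}^D(-1)^{h-g_0}\binom h{g_0}\binom gh .$$

The sum over copies of $\prod\binom{g(e,v)}{h(e,v)}$ is a sum of counts $N(T',I)$. Here $T'$ is obtained by attaching $h(e,v)$ leaves at $v$ just after $e$, with arbitrary predicates and positions. These leaves are not sources. ∎

A *schedule* is a finite sequence of *phases*, each carrying a predicate. In a *phased* instance, each constraint belongs to a phase carrying its predicate, and phases weakly increase at each variable. The instance is *proper* if they strictly increase, so that each phase is a matching.

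Let $\hom(T,I)$ count phase-preserving homomorphisms. For proper $I$,
$$N(T,I)=\sum_{T'}\hom(T',I),\tag{1}$$
where $T'$ ranges over the proper phasings of $T$.

**Lemma 3 (boundedly many phases).** For all $D$ and $\eta>0$ there are a schedule, an integer $M$, and a map $I\mapsto I^*$ from ordered instances of degree at most $D$ to proper phased instances, such that:

1. $|I^*|=M|I|$ and $\mathrm{val}(I)\le\mathrm{val}(I^*)\le\mathrm{val}(I)+\eta$;
2. for every $t$ and every phased tree $T$ with at most $t$ sources, $I\mapsto\hom(T,I^*)$ is $t$-linear.

*Proof.* Let $S$ be large. A phase is a tuple $(\tau,s_1,\dots,s_k,f)$, where $\tau\in[D]^S$, the $s_a\in[S]$ are distinct, and $f\in\mathcal F$. Order phases lexicographically by $\tau$, breaking ties in a fixed way.

For each constraint $f(v_1,\dots,v_k)$ of $I$ whose rank at $v_a$ is $\tau_{s_a}$ for all $a$, put into this phase the constraint
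$$f\big((v_1,\tau_{<s_1}),\dots,(v_k,\tau_{<s_k})\big).$$
Within a phase, a variable $(v,w)$ determines $s_a$, hence a rank at $v$, hence the constraint. So $I^*$ is proper. Each constraint has $M=(S)_kD^{S-k}$ copies, where $(S)_k$ is the falling factorial. Lifting assignments gives $\mathrm{val}(I^*)\ge\mathrm{val}(I)$.

For an assignment $y$ of $I^*$ and uniform $\tau$, put
$$A_{v,i,b}=\frac DS\sum_{s}\mathbf 1[\tau_s=i,\ y(v,\tau_{<s})=b],\qquad P_{v,b}=\frac1S\sum_s\mathbf 1[y(v,\tau_{<s})=b].$$
Their difference is a sum of martingale differences, and $\mathbb E(A_{v,i,b}-P_{v,b})^2\le D/S$.

Average over $\tau$ and over constraints $f(v_1,\dots,v_k)$ of $I$, with ranks $i_1,\dots,i_k$. Allowing equal $s_a$ only adds terms, so the value of $y$ is at most
$$\frac{S^k}{(S)_k}\,\mathbb E\sum_{b\in f^{-1}(1)}\prod_aA_{v_a,i_a,b_a}.$$
Replacing $A$ by $P$ changes the expectation by at most $q^kkD^{k-1}\sqrt{D/S}$. After replacement, it is the expected value of a random assignment of $I$. Part 1 follows for large $S$.

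For part 2, the phases of $T$ prescribe a prefix and a rank at each occurrence. If two prefixes at one variable disagree, the count is zero. Otherwise $\hom(T,I^*)$ counts homomorphisms to $I$ with the prescribed ranks. At each variable the rank is the digit following a common prefix, so ranks weakly increase. Apply Lemma 2. ∎

**Lemma 4 (from approximate to exact).** For all $D,t$ and $\eta>0$ there are $\delta>0$ and a finite set $\mathcal T$ of trees with at most $t$ sources with the following property. If $I,J$ have degree at most $D$ and
$$\big|N(T,I)/|I|-N(T,J)/|J|\big|\le\delta\qquad(T\in\mathcal T),$$
then there is a pair $\hat I\equiv_t\hat J$ with values within $\eta$ of $\mathrm{val}(I)$ and $\mathrm{val}(J)$, respectively.

*Proof.* By taking disjoint copies, assume $|I|=|J|=m$. Apply Lemma 3 with $\eta/2$, obtaining $K$ phases.

In a proper instance, each non-source immediately follows another constraint at some variable. Each constraint has at most $k$ immediate successors, and phases increase along successors. Therefore
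$$\text{a proper $K$-phase instance with $r$ sources has at most $rk^K$ constraints.}\tag{2}$$
So the set $\mathcal P$ of isomorphism types of proper phased trees with at most $t$ sources is finite. Let $\mathcal T$ consist of the trees used in Lemma 3(2) for members of $\mathcal P$. Then
$$\Delta_T:=\hom(T,I^*)-\hom(T,J^*)=O(\delta m)\qquad(T\in\mathcal P).$$

In the incidence graph of a proper tree, the neighbours of each node are distinguished by phase or position. Homomorphisms between proper trees are thus locally injective, hence injective. An automorphism preserves the bipartition, so it fixes a central node and is the identity. The matrix $(\hom(T,T'))_{T,T'\in\mathcal P}$, ordered by size, is therefore unitriangular.

Write $\Delta_T=\sum_{T'}a_{T'}\hom(T,T')$ with integers $a_{T'}=O(\delta m)$. Add $a_{T'}$ disjoint copies of $T'$ to $J^*$ if $a_{T'}>0$, and $-a_{T'}$ copies to $I^*$ otherwise. By (1) the results are $t$-equivalent. Their values changed by $O(\delta)$, so a small $\delta$ suffices. ∎

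## 3. The lower bound

We prove Theorem 1(1). The case of equivalence for all $t$ is included as $t=\infty$, with $u^\infty=0$ for $0<u<1$.

### 3.1 A path of random streams

Fix a small $\eta>0$ and apply Lemma 3 to $I$ and $J$. The results have $K_0$ phases and the same number $m_*$ of constraints. Add isolated variables so that they have disjoint variable sets of equal size $n_0$. Call these $2n_0$ variables *types*.

Repeat each phase $L$ times consecutively, where $L$ is a large constant. This gives $K=LK_0$ *rounds*. Set
$$\lambda=\eta^{k-1}/2,\qquad\kappa=\eta\lambda n_0^{-k}/K_0,\qquad\rho_*=1-\eta .$$

For $\theta\in[\eta,1-\eta]$, let $\pi_\theta$ give mass $\theta/n_0$ to each type from $I^*$ and $(1-\theta)/n_0$ to each type from $J^*$. Define $W_j$ on $k$-tuples of types as follows. It equals $\lambda\theta^{1-k}$ on scopes of constraints of $I^*$ in the phase of round $j$. It equals $\lambda(1-\theta)^{1-k}$ on such scopes of $J^*$, and is zero elsewhere.

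For $\rho\in[0,1]$ and $k\mid n$, generate a stream:

1. Draw hidden types $x\sim\pi_\theta^n$.
2. For each round $j$, cut an independent uniform permutation of $[n]$ into $k$-tuples, called edges. They form a matching $M_j$. Edges of different rounds are regarded as distinct.
3. Independently for $e\in M_j$, draw a bit $z_e$ with mean $p_e=\kappa+W_e$, where $W_e=W_j(x_e)$. Note that $p_e\in[\kappa,1-\kappa]$. Write $z_j=(z_e)_{e\in M_j}$.
4. Independently with probability $1-\rho$, replace each bit by a fresh bit of mean $\bar p_j=\kappa+\mathbb EW_j$.
5. Round by round, output the round's predicate on each edge whose final bit is 1.

**Lemma 5.** For large $L$ and $\rho=\rho_*$, with probability $1-o(1)$ the stream has value $\theta\,\mathrm{val}(I)+(1-\theta)\mathrm{val}(J)\pm O(\eta)$, with an absolute implied constant.

*Proof.* Fix $x$ with type frequencies $\pi_\theta+o(1)$, and put $Q=Ln\lambda n_0^{-k}m_*/k$. An edge is output with probability $\rho_*W_e+\kappa+\eta\,\mathbb EW_j$. The last two terms contribute at most $2\eta Q$ constraints in expectation. The first contributes $(\rho_*+o(1))Q$.

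An assignment of $[n]$ induces a distribution of values on each type. Let $a$ and $b$ be the expected values in $I^*$ and $J^*$ under independent rounding of these distributions. The first term contributes $\rho_*Q(\theta a+(1-\theta)b+o(1))$ satisfied constraints in expectation. Always $a\le\mathrm{val}(I^*)$ and $b\le\mathrm{val}(J^*)$, and some assignment attains both.

A transposition in one permutation, or a change to one edge's coins, changes each count by at most 2. By Azuma's inequality, a deviation of $\eta Q$ has probability at most $2e^{-cLn}$, where $c>0$ is independent of $L$. For large $L$, take a union bound over the $q^n$ assignments. ∎

Fix an $s$-bit algorithm and its random coins. We may assume $s\ge\log_2n$. Let $A(\theta,\rho)$ be its acceptance probability. We will show that, if $u=s/n$ is below a small constant, then uniformly in $\theta$,
$$|\partial_\theta A(\theta,\rho_*)|\le O\big(\sqrt{nu^{t+1}}+\sqrt u\big)+2^{-s}.\tag{3}$$
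For small $\eta$, Lemma 5 makes $\theta=1-\eta$ a yes-distribution and $\theta=\eta$ a no-distribution. Integrating (3) and averaging over the coins then proves Theorem 1(1).

Below, $C$ denotes constants independent of $n$, $s$, $\theta$ and the algorithm.

### 3.2 Expanding the derivative

A *pattern* is a proper phased instance whose phases are the rounds. Every set of edges of $M=\bigsqcup_jM_j$ is a pattern. Define
$$d_\theta(H)=\mathbb E_x\prod_{e\in H}W_e.$$
This is multiplicative over connected components.

If $H$ is connected, with $\ell$ edges and $v$ vertices, its *excess* is $g=(k-1)\ell+1-v\ge0$. The excess is zero exactly for trees. Reading each round as its phase,
$$d_\theta(H)=\lambda^\ell n_0^{-v}\big(\theta^{1-g}\hom(H,I^*)+(1-\theta)^{1-g}\hom(H,J^*)\big).$$
Thus $|d'_\theta(H)|\le C^\ell$. By Lemma 3, $d'_\theta(H)=0$ if $H$ is a tree with at most $t$ sources. In particular, $\bar p_j$ does not depend on $\theta$.

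Given $M$, let $F$ be the multilinear extension of the algorithm's acceptance indicator, as a function of the final bits. Put $F_\rho(z)=F(\rho z+(1-\rho)\bar p)$. Then
$$A(\theta,\rho)=\mathbb EF_\rho(z)=\mathbb EF_\rho(p),$$
which also defines $A$ for complex $\rho$.

Write $\partial_S$ for the mixed derivative in the coordinates $S$. Taylor expansion at the constant vector $\kappa$ gives
$$\mathbb E_xF_\rho(p)=\sum_{S\subseteq M}d_\theta(S)\,\partial_SF_\rho(\kappa).$$

For connected $R\subseteq M$, let $\Gamma(R)$ be the set of edges meeting $R$, including $R$. Let $p^R$ equal $\kappa$ on $\Gamma(R)$ and $p$ elsewhere. Differentiate one component $R$ of $S$ at a time and sum over the other components. This gives
$$\partial_\theta\mathbb E_xF_\rho(p)=\sum_{R\text{ connected}}d'_\theta(R)\,\mathbb E_x\partial_RF_\rho(p^R).$$
Expanding $\partial_RF_\rho(p^R)$ around $p$ yields
$$\partial_\theta A=\sum_{\ell\ge1}\Phi_\ell(\rho),\qquad\Phi_\ell(\rho)=\mathbb E\sum_{\substack{S\subseteq M\text{ connected}\\|S|=\ell}}c_S\,\partial_SF_\rho(p),\tag{4}$$
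where
$$c_S=\sum_{\substack{R\text{ connected}\\R\subseteq S\subseteq\Gamma(R)}}d'_\theta(R)\prod_{e\in S\setminus R}(-W_e).$$

For fixed $\theta$, the coefficient $c_S$ depends only on $S$ and $x$, and $|c_S|\le C^{|S|}$. By Lemma 1, **$c_S=0$ whenever $S$ is a tree with at most $t$ sources**.

Let $\chi_e=(z_e-p_e)/\sqrt{p_e(1-p_e)}$ and $\chi_S=\prod_{e\in S}\chi_e$. Given $x$ and $M$, these functions are orthonormal. By multilinearity,
$$\Phi_\ell(\rho)=\mathbb E[F_\rho(z)X_\ell],\qquad X_\ell=\sum_S\tilde c_S\chi_S,\qquad\tilde c_S=\frac{c_S}{\prod_{e\in S}\sqrt{p_e(1-p_e)}},\tag{5}$$
where $S$ ranges as in (4).

Since $M$ has degree $K$, each edge lies in at most $C^\ell$ connected sets of size $\ell$. So $|X_\ell|\le nC^\ell$. Also $|\partial_SF_\rho(p)|\le(2\rho)^{|S|}$ for $\rho\in[0,1]$, and hence
$$|\Phi_\ell(\rho)|\le n(C\rho)^\ell\qquad(0\le\rho\le1).\tag{6}$$

### 3.3 Small subgraphs

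We use hypercontractivity [O'D14, Theorem 10.21]. For independent bits with means in $[\kappa,1-\kappa]$, a real polynomial $P$ of degree $d$ satisfies $\|P\|_r\le(r/\kappa)^{d/2}\|P\|_2$ for $r\ge2$.

**Lemma 6.** Let $\sigma$ be jointly distributed with such bits and take at most $2^s$ values. Put $b(S)=\mathbb E[\chi_S\mid\sigma]$. For a fixed set $Q$ and $0\le d\le s$,
$$\mathbb E\sum_{(e_1,\dots,e_d)}b(Q\cup\{e_1,\dots,e_d\})^2\le\kappa^{-|Q|}(4s/\kappa)^d,$$
where the sum is over tuples of distinct coordinates outside $Q$.

*Proof.* We have $\chi_Q^2\le\kappa^{-|Q|}$, which settles $d=0$. For $d\ge1$, let $U$ range over $d$-sets disjoint from $Q$. For each value of $\sigma$, choose $P=\sum_Ua_U\chi_U$ of norm one with
$$\sum_Ub(Q\cup U)^2=\mathbb E[\chi_QP\mid\sigma]^2.$$
By Hölder's inequality and hypercontractivity, this is at most $\kappa^{-|Q|}(r/\kappa)^d\Pr[\sigma]^{-2/r}$.

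Take $r=2s/d$. Jensen's inequality gives $\mathbb E\Pr[\sigma]^{-2/r}\le2^{2s/r}=2^d$. Finally, multiply by $d!\le d^d$. ∎

**Lemma 7.** Let $B=k^K$ and $\rho\in[0,1]$. If $\max(s,\ell)\le un$ and $u\le1/(2k)$, then
$$|\Phi_\ell(\rho)|^2\le C^\ell\big(nu^{\max(t+1,\ell/B)}+u^{\max(1,\ell/B)}\big).$$

*Proof.* Since $\Phi_1=0$, assume $\ell\ge2$. Let $\sigma_j$ be the memory state after round $j$, and let $\mathcal H_j=(x,M_{\le j},\sigma_{\le j})$.

Given $x$ and $M$, the joint law of the bits and states is
$$\prod_i\Pr[z_i\mid x,M_i]\,\Pr[\sigma_i\mid\sigma_{i-1},M_i,z_i].$$
So, given $\mathcal H_j$, the vectors $z_1,\dots,z_j$ are independent, with moments $b_i(U)=\mathbb E[\chi_U\mid\mathcal H_i]$ for $U\subseteq M_i$.

*Reduction to counting.* Write $S_i=S\cap M_i$. Let $X_{\ell,j}$ be the part of $X_\ell$ from sets whose last round is $j$, and let $\mathcal G=(\mathcal H_{j-1},M_j,z_j)$.

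Given $\mathcal G$, acceptance is independent of $z_1,\dots,z_{j-1}$. So the contribution of $X_{\ell,j}$ to (5) is at most, in absolute value, the $L^2$ norm of
$$\mathbb E[X_{\ell,j}\mid\mathcal G]=\sum_S\tilde c_S\,\chi_{S_j}\prod_{i<j}b_i(S_i).$$
Given $(\mathcal H_{j-1},M_j)$, the characters of $z_j$ are orthonormal. Each nonempty $S_j$ arises from at most $C^\ell$ connected sets $S$. By Cauchy–Schwarz, the squared norm is at most
$$C^\ell\,\mathbb E\sum_{S:\,c_S\ne0}\ \prod_{i<j}b_i(S_i)^2.\tag{7}$$

*One pattern.* Fix a connected pattern $H$ with $\ell$ edges, last round $j$, excess $g$ and $r$ sources. Let $o(e)$ be the number of vertices of $e$ that appear in earlier rounds of $H$. The sources are exactly the edges with $o(e)=0$.

Embed $H$ in $M$ round by round. Fix $\mathcal H_{i-1}$ and an embedding of the rounds before $i$. The matching $M_i$ is still uniform.

Suppose round $i$ of $H$ has $h$ non-sources and $d$ sources. There are at most $\prod n^{k-o(e)}$ placements of the new vertices of the non-sources, where the product is over these $h$ edges. Each placement lies in $M_i$ with probability
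$$(n/k)_h/(n)_{kh}\le2^{kh}n^{(1-k)h}.$$
So the expected number of valid placements is at most $2^{kh}\prod n^{1-o(e)}$.

Now fix $M_i$ and a valid placement, with image $Q$. If $i<j$, sum the weight $b_i(S_i)^2$ over placements of the $d$ sources. By Lemma 6, with $un$ in place of $s$, the expectation is at most $C^{h+d}(un)^d$. Round $j$ carries no weight. It also has no sources, since $H$ is connected and $\ell\ge2$.

Multiply these conditional bounds. Since $\sum_{e\in H}(1-o(e))=1-g$, the total expected weight of embeddings of $H$ is at most
$$C^\ell u^rn^{1-g}.\tag{8}$$

*Summing over patterns.* There are at most $C^\ell(k\ell)^g$ connected patterns with $\ell$ edges and excess $g$. To see this, explore a pattern breadth-first. At each vertex, record the rounds and positions of its unexplored edges. For every other slot of these edges, record whether its vertex is new. Exactly $g$ slots hold old vertices, and each has at most $k\ell$ choices.

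By (2), $r\ge\max(1,\ell/B)$. Patterns contributing to (7) with $g=0$ also have $r\ge t+1$. For the others, use $\sum_{g\ge1}(k\ell)^gn^{1-g}\le2k\ell$. Summing (8) over patterns, and then over the $K$ choices of $j$, proves the lemma. ∎

### 3.4 Large subgraphs

**Lemma 8.** There is a bounded convex open set $\Omega\subset\mathbb C$ containing $[0,1)$, independent of $n$, $s$, $\theta$ and the algorithm, such that $\mathbb E|F_\rho(z)|\le2^{Ks}$ for all $\rho\in\Omega$.

*Proof.* Let $\chi$ be the standardization of a bit with mean in $[\kappa,1-\kappa]$. For complex $a,b$, put $T_\rho(a+b\chi)=a+\rho b\chi$. Let $Y=|a|^{2K-2}|b|^2+|b|^{2K}$.

When $\mathbb E|a+\rho b\chi|^{2K}$ is expanded, the terms of first order in $\chi$ vanish. So for $|\rho|\le1$,
$$\mathbb E|a+\rho b\chi|^{2K}\le|a|^{2K}+C|\rho|^2Y.$$
On the other hand,
$$\mathbb E|a+b\chi|^{2K}\ge(|a|^2+|b|^2)^K\ge|a|^{2K}+Y/2 .$$
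Thus $T_\rho$ contracts $L^{2K}$ for $\rho$ in a small disc around 0. It also does so at $\rho=1$, and it is affine in $\rho$. So it is a contraction on the convex hull of the disc and 1. Let $\Omega$ be the interior of this hull. Applying the bound one coordinate at a time shows that tensor powers of $T_\rho$ are contractions too.

Given $M$, write $F=\sum\prod_jh_j(z_j)$. The sum is over at most $2^{Ks}$ accepting sequences of states, and $h_j$ indicates the required transition in round $j$. Then $F_\rho=\sum\prod_jT_\rho h_j$.

Given only $M$, the bits within round $j$ are independent with mean $\bar p_j$, because $M_j$ is a matching. Different rounds are dependent, but Hölder's inequality still gives
$$\mathbb E\prod_j|T_\rho h_j|\le\prod_j\|T_\rho h_j\|_{2K}\le1.\qquad∎$$

Let $\Psi=\sum_{\ell>s}\Phi_\ell$, a polynomial in $\rho$. We bound it on $\Omega$ and on a short real interval.

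First,
$$\partial_\theta A=\mathbb E\big[F_\rho(z)\,\partial_\theta\log\Pr\nolimits_\theta(x,z\mid M)\big],$$
and the logarithmic derivative is $O(n)$. Write $\Psi=\partial_\theta A-\sum_{\ell\le s}\Phi_\ell$. Lemma 8, (5) and $n\le2^s$ give a constant $C_1$ with
$$\sup_\Omega|\Psi|\le2^{C_1s}.$$

Second, by (6) there is a constant $\rho_0\in(0,\rho_*)$ with $|\Phi_\ell|\le n2^{-\ell}$ on $[0,\rho_0]$. Fix a large integer $\Lambda$ and use this bound for $\ell>\Lambda s$. For $s<\ell\le\Lambda s$, use Lemma 7 with $u=\Lambda s/n$. If $s/n$ is small enough in terms of $\Lambda$, it gives $|\Phi_\ell|\le\sqrt{2n}\,2^{-\Lambda\ell}$. Hence
$$\sup_{[0,\rho_0]}|\Psi|\le4n2^{-\Lambda s}\le2^{-(\Lambda-2)s}.$$

Apply the two-constants theorem [Ran95, §4.3] in $\Omega\setminus[0,\rho_0]$. It gives
$$|\Psi(\rho_*)|\le\Big(\sup_{[0,\rho_0]}|\Psi|\Big)^{\omega}\Big(\sup_\Omega|\Psi|\Big)^{1-\omega},$$
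where $\omega>0$ is the harmonic measure of the slit seen from $\rho_*$. Neither $\omega$ nor $C_1$ depends on $\Lambda$. Choosing $\Lambda$ large gives $|\Psi(\rho_*)|\le2^{-s}$.

Finally, apply Lemma 7 with $u=s/n$ to the terms $\ell\le s$. For small $u$, the resulting geometric series sum to $O(\sqrt{nu^{t+1}}+\sqrt u)$. This proves (3), and with it Theorem 1(1). ∎

## 4. The algorithm

**Proposition 9.** For all $t$ and $\varepsilon>0$ there is an $\widetilde O(n^{1-1/t})$-space algorithm with the following guarantee. On input $I_0$ it outputs $w$ such that, with probability at least $2/3$:

- $w\le\mathrm{val}(I_0)$;
- some pair $I\equiv_tJ$ has $\mathrm{val}(I)\ge\mathrm{val}(I_0)-\varepsilon$ and $\mathrm{val}(J)\le w+\varepsilon$.

This completes Theorem 1. For part 2, accept when $w>\beta$. For the algorithm in part 3, note that $w\ge\alpha_t\mathrm{val}(I_0)-2\varepsilon$ and $\mathrm{val}(I_0)\ge q^{-k}$. The lower bound in part 3 follows from part 1.

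*Proof.* Let $\eta=\varepsilon/6$, let $L$ be a large constant, and put $D=L^{L+1}$. Take $\mathcal T$ and $\delta$ from Lemma 4.

**Step 1: sparsify.** Run in parallel for $O(\log n)$ guesses $\hat m$ of $|I_0|$, and finally use a guess that is correct within a factor of two. Abort any run that exceeds its space budget.

Keep each constraint with probability $\min(1,Cn/\hat m)$. By Chernoff and a union bound over assignments, with probability at least $0.99$ the value changes by at most $\eta$ and $\Theta(\min(n,\hat m))$ constraints remain. Repeat each surviving constraint $L$ times. Call the result $I_1$, and let $m=|I_1|$.

**Step 2: reduce degrees using only the future.** Choose $a\in\{0,\dots,L-1\}$ uniformly. An occurrence that is $r$-th from the end at its variable has *scale*
$$\big\lfloor(\lfloor\log_Lr\rfloor-a)/L\big\rfloor.$$
For each of the $O(\log n)$ possible scales $j$, every occurrence independently draws a uniform *bucket* in $[B_j]$, where $B_j=\lceil L^{a+Lj}\rceil$.

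The *class* of an occurrence consists of its variable, its scale, and its bucket at that scale. It *overflows* if at least $D$ later occurrences have the same class. Form $I'$ by giving each overflowing occurrence a fresh variable, and each other occurrence a variable named by its class. Then $I'$ has degree at most $D$, and $\mathrm{val}(I')\ge\mathrm{val}(I_1)$.

We claim that $\mathrm{val}(I')\le\mathrm{val}(I_1)+2\eta$ with probability at least $0.9$.

Call a variable of degree $d$ *bad* if $\lfloor\log_Ld\rfloor\equiv a\pmod L$. This has probability $1/L$. For a good variable with top scale $j$, we have $B_j\le d/L$, using $d\ge L$. At most $d/L$ of its occurrences have lower scale. Also, any occurrence overflows with probability at most $L^L/D=1/L$, by Markov's inequality.

Call a constraint *exceptional* if it involves a bad variable, an occurrence below top scale, or an overflow. The expected fraction of exceptional constraints is at most $3k/L$.

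For comparison, let $I''$ leave bad variables intact and split all occurrences of each good variable by their buckets at its top scale. It has at most $km/L$ variables. Given $a$, its constraints are independent, and every fixed assignment has expected value at most $\mathrm{val}(I_1)$. So
$$\Pr[\mathrm{val}(I'')>\mathrm{val}(I_1)+\eta]\le q^{km/L}e^{-2\eta^2m}.$$
This is small for large $L$, since $m\ge L$. The instances $I'$ and $I''$ agree outside the exceptional constraints, so Markov's inequality proves the claim.

**Step 3: estimate the counts in $I'$.** Sample each constraint independently with probability $p=\min(1,C'\min(n,\hat m)^{-1/t})$. Let $h$ be the largest size of a tree in $\mathcal T$. *Track* each sampled constraint with budget $h$, where tracking with budget $b$ means:

- Store the constraint, its stream position and all its buckets.
- For each of its occurrences, count the later occurrences of that variable.
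- If $b>0$, then for each of its occurrences and each scale $j$, find the first $D$ later occurrences of the same variable with the same scale-$j$ bucket. Track their constraints with budget $b-1$.

Each sample generates $O(\log n)^h$ records. With probability at least $0.99$, the total space is $\widetilde O(n^{1-1/t})$.

At the end, the counters reveal the scale of every stored occurrence. Scales never increase with time at a variable. So a record with positive budget reveals which of its occurrences overflow, its variables in $I'$, and all its forward neighbours in $I'$. By Lemma 1, we see every copy of $T\in\mathcal T$ whose source images were all sampled.

Count each such copy with weight $p^{-r}$, where $r\le t$ is its number of distinct source images. This estimates $N(T,I')$ without bias. There are $O(m)$ copies, and each shares constraints with $O(1)$ others. The variance is therefore $O(mp^{-t})$, and it is zero if $p=1$. For large $C'$, with probability at least $0.9$ all estimates are within $\delta m/4$.

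**Step 4: output.** Call $(N(T,I')/m)_{T\in\mathcal T}$ the *profile* of $I'$. Profiles lie in a bounded set. Round the estimate to a point $g$ of a fixed finite grid, so that $g$ is within $\delta/2$ of the profile in each coordinate.

Let $\nu(g)$ be the infimum of the values of ordered instances of degree at most $D$ whose profile is within $\delta/2$ of $g$. Output a rational $w\in[\nu(g)-4\eta,\nu(g)-3\eta]$. These outputs form a finite table independent of $n$.

Then $w\le\mathrm{val}(I')-3\eta\le\mathrm{val}(I_0)$. Moreover, some instance of degree at most $D$ and value at most $w+5\eta$ has profile within $\delta$ of that of $I'$. Lemma 4 supplies the required pair. ∎

## 5. Max-DICUT: proof of Theorem 2

We construct two $t$-equivalent graphs with a small directional bias. One is bipartite and gains linearly from the bias. The other has a positive definite adjacency form and gains only quadratically.

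### 5.1 Diagrams

Put $K=2t+1$. A *diagram* $G$ is a finite vertex set with involutions $a_1,\dots,a_K$ and a matching of directed edges, called *arrows*. The involutions may have fixed points. Call $G$ *lazy* if each vertex is moved by at most $t$ involutions. Let $Y$ be the diagram with two vertices, swapped by every involution and joined by one arrow.

A *coloured tree* is a graph-theoretic tree with edge colours in $\{0,\dots,K\}$, whose colour-0 edges are directed and also called arrows. Let $h(T,G)$ count the vertex maps $\phi$ that send arrows to arrows and satisfy $\phi(v)=a_j\phi(u)$ on each edge $uv$ of colour $j\ge1$.

Call $T$ *admissible* if some set of at most $t$ edges reaches all edges by steps between adjacent edges that never decrease colour. For a properly edge-coloured tree, this says that it has at most $t$ sources.

Let $\mathcal R$ be the set of isomorphism types of admissible, properly coloured trees in which every degree-one vertex lies on an arrow. We include the one-vertex tree.

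For admissible $T$, the function $h(T,\cdot)$ is zero or equals $h(T',\cdot)$ for some $T'\in\mathcal R$. Indeed, adjacent edges of equal colour can be merged, unless they are inconsistently directed arrows, in which case the count is zero. Once the colouring is proper, delete leaf edges of nonzero colour repeatedly. These operations preserve the count and, by Lemma 1, admissibility.

In a tree $T\in\mathcal R$, every arrow is a source. Every branch at a vertex contains an arrow. So $T$ has maximum degree at most $t$ and at most $2t$ leaves. It splits into at most $4t$ paths whose inner vertices have degree two. On such a path, any $2K+2$ consecutive edges include an interior local minimum of colour, which is a source. Hence $T$ has at most $\ell=5t(2K+2)=O(t^2)$ edges, and $|\mathcal R|\le2^{O(\ell\log K)}$.

**Lemma 10.** There are lazy diagrams $G_i$ and rationals $w_i$ such that
$$h(T,Y)=\sum_iw_ih(T,G_i)\quad(T\in\mathcal R),\qquad\sum_i|w_i||V(G_i)|\le2^{O(t^2\log(t+1))}.$$

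*Proof.* Turn $U\in\mathcal R$ into a diagram by letting $a_j$ swap the ends of each colour-$j$ edge and fix all other vertices. This diagram is lazy, and stays lazy when arrows are deleted.

Let $h^+(T,U)$ count the maps from $T$ to this diagram that cover every arrow. By inclusion–exclusion over deleted arrows, $h^+(\cdot,U)$ is a signed sum of at most $2^t$ functions $h(\cdot,G)$ with $G$ lazy.

Such a map has connected image containing all leaves of $U$, so it covers every edge of $U$. Let $Z$ be the set of edges of $T$ that it collapses. Contract $Z$, then repeatedly merge adjacent edges of equal colour, obtaining a tree $T[Z]$. The induced map $T[Z]\to U$ is surjective and locally injective, hence an isomorphism. So $Z$ determines $U$, and determines the map up to an automorphism of $U$.

For $T\in\mathcal R$ and any coefficients $c_U$, it follows that
$$\sum_{U\in\mathcal R}\frac{c_U}{|\mathrm{Aut}\,U|}h^+(T,U)=c_T+\sum_{Z\ne\emptyset}c_{T[Z]},$$
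where the last sum is over the sets $Z$ that occur.

Since $|T[Z]|\le|T|-|Z|$, we can choose integers $c_T$ by induction on size so that this equals $h(T,Y)$. We have $h(T,Y)\le2$, and there are at most $\ell^i$ sets $Z$ of size $i$. The same induction gives $|c_T|\le2(3\ell)^{|T|}$. The bound follows. ∎

The *double cover* of $G$ has vertex set $V(G)\times\mathbb Z_2$, and each involution and arrow also flips the second coordinate. It is bipartite, and its counts $h(T,\cdot)$ are twice those of $G$.

Choose a positive integer $\Lambda$ making every $\Lambda w_i$ an even integer. Define two disjoint unions:

- $G_{\rm no}$ has $\Lambda w_i$ copies of $G_i$ for each $w_i>0$.
- $G_{\rm yes}$ has $\Lambda$ copies of $Y$, and $\Lambda|w_i|/2$ double covers of $G_i$ for each $w_i<0$.

These diagrams have equal counts for all admissible trees. In particular, they have the same number $V$ of vertices and the same number $A\le V/2$ of arrows. Also
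$$\mu:=\Lambda/V\ge2^{-O(t^2\log(t+1))}.$$

### 5.2 From diagrams to streams

Let $L=\lceil2/\mu\rceil$ and let $R$ be large. Define a proper phased digraph $S(G)$ on $V(G)\times[R]$. Below, $(i,i')$ ranges over ordered pairs of distinct elements of $[R]$.

- First, for each $(i,i')$, there is a phase with an edge $(u,i)\to(v,i')$ for each arrow $u\to v$.
- Then, for $j=1,\dots,K$ in order and each $(i,i')$, there are $L$ phases, each with the edges $(v,i)\to(a_jv,i')$ for all $v$.

Consider a proper phased tree with at most $t$ sources. If its phases force conflicting second coordinates, it has no homomorphism to $S(G)$. Otherwise its homomorphism count is $h(T,G)$ for an admissible coloured tree $T$. By (1), $S(G_{\rm yes})\equiv_tS(G_{\rm no})$.

Both digraphs have $R(R-1)E$ edges, where $E=LKV+A$.

**The yes-instance.** Cut each piece of $G_{\rm yes}$ along its bipartition. Either orientation cuts exactly half of the involution edges. The better orientation cuts at least half of the arrows, and in each copy of $Y$ it cuts the only arrow. Thus
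$$\mathrm{val}(S(G_{\rm yes}))\ge\frac{E+\Lambda}{2E}.$$

**The no-instance.** Take a $\pm1$ assignment and let $y_v$ be its average on $\{v\}\times[R]$. For moved vertices use $y_vy_{a_jv}\ge-(y_v^2+y_{a_jv}^2)/2$. Laziness gives
$$\sum_{j,v}y_vy_{a_jv}\ge(K-2t)\sum_vy_v^2=\sum_vy_v^2 .$$
The number of cut edges is at most $R^2/4$ times
$$L\sum_{j,v}(1+y_v)(1-y_{a_jv})+\sum_{u\to v}(1+y_u)(1-y_v)\le E+\sum_v\big(2|y_v|-Ly_v^2\big)\le E+\frac VL .$$

Since $V/L\le\Lambda/2$, letting $R\to\infty$ gives
$$\alpha_t\le\frac12\cdot\frac{E+\Lambda/2}{E+\Lambda}=\frac12-\Omega(\mu^2/K).$$
Together with Theorem 1, this proves Theorem 2. ∎

## 6. Streaming versus sketching: proof of Theorem 3

### 6.1 A separation

A value of a variable $v$ consists of a colour $x_v\in\mathbb Z_3$ and six labels. There is one label in $[4+p]$ for each colour $i$ and position $p\in\{1,2\}$.

A binary predicate is specified by a colour $i$ and numbers $s_1\in[5]$, $s_2\in[6]$. Its occurrence at $v$ in position $p$ is *dirty* if $x_v=i$. It is *marked* if the $(i,p)$ label of $v$ equals $s_p$. A constraint on $u,v$ is satisfied exactly when:

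- neither occurrence is dirty; and
- $x_u=x_v$, or neither occurrence is marked.

Every instance has value at least $2/3$, by giving all variables the least frequent constraint colour.

**Sketching cannot beat $2/3$.** We use the following theorem of [CGSV24]. Let $\mathcal D_Y,\mathcal D_N$ be distributions on pairs $(f,a)\in\mathcal F\times[q]^k$ with the same marginal on $(f,a_p)$ for each $p$. Suppose $\mathbb E_{\mathcal D_Y}f(a)\ge\gamma$. Suppose also that $\mathbb E_{\mathcal D_N}f(b)\le\beta$ for every family $(P_\sigma)_{\sigma\in[q]}$ of distributions on $[q]$, where the $b_p\sim P_{a_p}$ are independent. Then sketching the $(\gamma-\varepsilon,\beta+\varepsilon)$-gap problem needs $\Omega(\sqrt n)$ space.

Choose the predicate uniformly, and fix all labels in $a$ to 1. In $\mathcal D_Y$, give both arguments the same random colour other than $i$. In $\mathcal D_N$, give them the two colours other than $i$, in random order. The marginals agree, and $\gamma=1$.

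The two arguments in $\mathcal D_N$ are always distinct, so by multilinearity it suffices to consider deterministic $P_\sigma$. If some constraint colour then has a dirty occurrence, the value is at most $2/3$. Otherwise every argument keeps its colour, and the value is $\frac45\cdot\frac56=\frac23$. So $\beta=2/3$.

**Streaming beats $2/3$.** To prove $\alpha_1>2/3$, it suffices to rule out, for some small $\varepsilon$, a pair $I\equiv_1J$ with $\mathrm{val}(I)\ge1-\varepsilon$ and $\mathrm{val}(J)\le2/3+\varepsilon$. Suppose there is one. Put $m=|I|=|J|$ and $\eta=\sqrt\varepsilon$.

The *view* of a variable lists its constraints in order. For each it records the predicate, the position, and the predicates and positions of the later constraints at the other endpoint. By Lemma 2, the number of variables whose view ends in a given nonempty list is 1-linear. Subtracting the counts for lists with one more entry shows that $I$ and $J$ have equally many variables with each view.

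Transport an optimal assignment of $I$ to $J$ along a view-preserving bijection. Both instances then have at most $2\varepsilon m$ dirty occurrences.

Call $(e,v)$ *$i$-heavy* if at least an $\eta$ fraction of the constraints at $v$ from $e$ onward have colour $i$. In either instance, at most $2\varepsilon m/\eta$ occurrences $(e,v)$ are $x_v$-heavy. This follows by considering the earliest such occurrence at each variable.

Call a non-dirty occurrence $(e,u)$ a *witness* if the other occurrence $(e,v)$ is heavy for the colour different from both $x_u$ and the colour of $e$. The number $Z$ of witnesses is the same in $I$ and $J$.

If a witness has $x_u\ne x_v$, then $(e,v)$ is dirty or $x_v$-heavy. Keeping all colours and randomizing all labels therefore gives
$$\mathrm{val}(J)\ge\tfrac23+Z/(6m)-O(\eta).$$
Hence $Z=O(\eta m)$.

Consider the two colours other than $x_v$ at a variable $v$ of $I$. For one of them, call it $i(v)$, all but $\eta\deg(v)$ of its occurrences are heavy for the other. Otherwise each colour would have more than $\eta\deg(v)$ exceptions, and the earliest exception would be heavy after all.

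Call the occurrences of colour $i(v)$ at $v$ *special*, and transport this definition to $J$. In $I$, a marked occurrence of a satisfied constraint forces equal colours. So all but $O(\eta m)$ marked special occurrences lie opposite a witness. Thus there are only $O(\eta m)$ marked special occurrences, in both instances.

Let $\mu m$ be the number of special occurrences. Choose a position $p$ holding at least half of them. In $J$, keep all colours and each label $(i(v),p)$, and randomize the other labels. A constraint with an unmarked special occurrence in position $p$ and no dirty occurrence is now satisfied with probability at least $4/5$. So
$$\mathrm{val}(J)\ge\tfrac23+\mu/15-O(\eta),$$
and $\mu=O(\eta)$.

Finally, let $c(v)$ be the colour other than $x_v$ and $i(v)$. Assigning colour $c(v)+1$ to each $v$ satisfies every constraint that had no dirty or special occurrence. So $\mathrm{val}(J)\ge1-O(\eta)$, a contradiction for small $\varepsilon$. ∎

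### 6.2 Max-3AND

Ratios below $2/9$ are achievable in logarithmic space [BHP+22], so $\alpha_1\ge2/9$ by Theorem 1. For the converse, we use the constraint distributions of [BHP+22] with orders that hide the planted assignment from forward exploration.

Fix a large $h$, and let $n\to\infty$ through suitable multiples. Create the following $n$ variables.

- For each $c\in[h]$, take $n2^{-c}$ variables of degree $2^c-1$ with planted value $(-1)^c$.
- Take $n2^{-h}$ further variables of degree $2^h-1$. Two thirds have planted value $(-1)^{h+1}$, and the rest have $(-1)^h$.

The $r$-th occurrence from the end of a variable is a literal of sign $(-1)^i$, where $2^{i-1}\le r<2^i$. It *agrees* if its sign is the planted value. There are $hn$ occurrences in total.

For each $r$, exactly two thirds of the occurrences with index $r$ agree. This follows by downward induction on $i$: half of them come from $c=i$ and all agree, while one third of the remainder agree.

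Partition the occurrences uniformly at random into ordered triples, subject to one of two conditions. In $I$, each triple has three or zero agreeing occurrences. In $J$, each has exactly two. Delete the triples with a repeated variable, of which there are $O_h(1)$ in expectation. The planted assignment gives $\mathrm{val}(I)\ge2/3-o(1)$.

For variables of the first kind, the number of agreeing occurrences minus twice the number of disagreeing ones is 0 or 1. The other variables hold at most $n$ occurrences. So for any assignment, the fractions $P$ of agreeing and $P'$ of disagreeing occurrences whose variables take their planted values differ by $O(1/h)$. The assignment's expected value in $J$ is
$$P^2(1-P')+o(1)\le4/27+O(1/h).$$
By Azuma's inequality, a deviation of $\varepsilon$ has probability $e^{-\Omega(\varepsilon^2hn)}$. For large $h$, a union bound gives $\mathrm{val}(J)\le4/27+2\varepsilon$ with high probability.

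Now explore forward to a fixed depth from a random constraint. With probability $1-o(1)$ the exploration meets no cycle. Positions in each new triple are uniform. The indices $r$ of newly reached occurrences are asymptotically independent, and their law is the same for agreeing and disagreeing occurrences. These indices determine the signs and the numbers of later occurrences.

The exploration therefore has the same limiting law in $I$ and $J$. By bounded differences, the normalized count of each one-source tree converges in probability to the same constant in both. Lemma 4, with $D=2^h$, gives exactly 1-equivalent pairs with values at least $2/3-\varepsilon$ and at most $4/27+3\varepsilon$. Hence $\alpha_1\le2/9$. ∎
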